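\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Lower bounds for vertical decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
The vertical decomposition cuts the cells of an arrangement of $n$
surfaces in $\R^d$ into pieces of constant complexity. By results of
Chazelle, Edelsbrunner, Guibas and Sharir and of Koltun, it has
$O(n^{2d-4+\eps})$ cells for every fixed $d\ge4$. A long-standing
question asks whether, for $d\ge5$, the exponent can be lowered to $d$.

We show that the exponent $2d-4$ is optimal. We construct arrangements
of $n$ quadrics, and of $n$ simplices, in which a single cell is cut into
$\Omega(n^{2d-4})$ pieces. Hyperplanes behave almost as badly: there are
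convex polytopes with at most $n$ facets whose vertical decomposition
has $\Omega(n^{2d-12})$ cells.

We also show that a good choice of coordinates does not help. For each
of the three kinds of surfaces, one arrangement attains the bound in all
affine coordinate systems at once.
\end{abstract}

\section{Introduction}

Let $\A$ be an arrangement of $n$ algebraic surfaces, or surface patches,
of constant description complexity in $\R^d$. It has $O(n^d)$ cells, but
an individual cell can be very complicated. Many arguments based on
random sampling require a subdivision into cells of constant complexity,
and the standard way to get one is the \emph{vertical decomposition}
\cite{AS,CEGS}. One cuts every cell by walls parallel to the last
coordinate axis into prisms with one floor and one ceiling, projects each
prism to $\R^{d-1}$, and decomposes the projection recursively.
Section~\ref{s:witness} gives the details.

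This paper is concerned with the worst-case number of cells in the
decomposition. Throughout, $d$ is fixed, and the implicit constants may
depend on it.

\paragraph{Upper bounds.}
Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS} proved a bound of
$O(n^{2d-3+\eps})$ for $d\ge3$. Koltun gained a factor of $n$ by
analyzing the four-dimensional case:

\begin{theorem}[Koltun \cite{K1}]\label{t:upper}
For every $d\ge4$ and $\eps>0$, the vertical decomposition of an
arrangement of $n$ algebraic surfaces or surface patches of constant
description complexity, in general position in $\R^d$, has
$O(n^{2d-4+\eps})$ cells.
\end{theorem}

\paragraph{Lower bounds.}
The arrangement itself gives the lower bound $\Omega(n^d)$, and we know
of no earlier bound with a larger exponent. Closing the gap for $d\ge5$
is Problem~19 of The Open Problems Project \cite{TOPP}, and the usual
conjecture has been that the truth is close to $n^d$. See Agarwal, Ezra
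and Sharir \cite{AES} for background and for recent results in dimensions
three and four.

Our first theorem shows that the exponent in Theorem~\ref{t:upper}
cannot be improved in any dimension.

\begin{theorem}\label{t:quadrics}
For every $d\ge3$ and every $n$ there is an arrangement of $n$ quadrics
in $\R^d$ whose vertical decomposition has $\Omega(n^{2d-4})$ cells, all
inside one cell of the arrangement. The same holds for
$(d-1)$-dimensional simplices in place of quadrics.
\end{theorem}

The statement about one cell is of interest already for $d=4$. A single
cell has complexity $O(n^{d-1+\eps})$ \cite{Basu}, and for $d=3$ its
vertical decomposition obeys the same bound \cite{SS}. By
Theorem~\ref{t:quadrics}, this fails for every $d\ge4$.

\subsection{Hyperplanes and convex polytopes}

For hyperplanes in $\R^4$, Guibas, Halperin, Matou\v{s}ek and Sharir
\cite{GHMS} proved the bound $O(n^4\log n)$. Koltun \cite{K2} removed
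the logarithm, which gives $O(n^{2d-4})$ for all $d\ge4$. The gap
between $n^d$ and $n^{2d-4}$ has remained in this case too; see Ezra,
Har-Peled, Kaplan and Sharir \cite{EHKS}.

The cell in Theorem~\ref{t:quadrics} is far from convex, so one might
hope that hyperplanes behave much better. They do not:

\begin{theorem}\label{t:hyperplanes}
For every $d\ge7$ and every sufficiently large $n$ there is a convex
polytope in $\R^d$ with at most $n$ facets whose vertical decomposition
has $\Omega(n^{2d-12})$ cells. In particular, this lower bound holds for
arrangements of $n$ hyperplanes.
\end{theorem}

Thus the exponent for hyperplanes is $2d-O(1)$, and it exceeds $d$ for
$d\ge13$. For comparison, the polytope has only
$O(n^{\lfloor d/2\rfloor})$ faces.

The examples in both theorems are stable under small perturbations, so
they can be taken in general position.

\subsection{Changing the coordinates}

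The decomposition depends on the coordinate system, which in applications
is usually free to be chosen. This freedom does not improve the bounds.

\begin{theorem}\label{t:frames}
For every $d\ge3$ and every $n$ there is an arrangement of $n$ quadrics,
and one of $n$ simplices, in $\R^d$ whose vertical decomposition has
$\Omega(n^{2d-4})$ cells in every affine coordinate system. For $d\ge7$
the same holds for hyperplanes, with the bound $\Omega(n^{2d-12})$.
\end{theorem}

Our proofs use an idea of Bukh, Matou\v{s}ek and Nivasch \cite{BMN}, who
attribute its planar form to Boros and F\"uredi \cite{BF}: let the
parameters grow so fast that every relevant sign is decided by one
dominant term. In \cite{BMN} this determines, one coordinate at a time,
which simplices contain a given point. Here it determines, one coordinate
at a time, whether a surface meets the floor or the ceiling of a prism.
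We combine it with the fact that composing folding maps multiplies their
numbers of pieces, which is familiar from the study of neural networks
\cite{MPCB,Tel}. The fibers in Section~\ref{s:hyperplanes} are deformed
cubes of the Klee--Minty type; see \cite{AZ}.

\section{Witnesses for cells}\label{s:witness}

We first recall the decomposition, adding labels to keep track of the
surfaces. It proceeds in rounds. The cells of round~$1$ are the
full-dimensional cells of $\A$, and each of their facets is labeled by the
surface containing it.

A cell $C$ of round $t$ is an open subset of $\R^{d-t+1}$, and the last
coordinate direction is called vertical. Inside $C$ one erects vertical
\emph{walls} from the ridges and other singular points of $\partial C$,
and from the points of $\partial C$ with a vertical tangent hyperplane.
The walls extend until they hit $\partial C$. They cut $C$ into
\emph{prisms}, each having at most one facet as its \emph{floor} and at
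most one as its \emph{ceiling}. The projections of the prisms are the
cells of round $t+1$, and each is treated separately. If a facet of such
a projection comes from a ridge between the floor or ceiling and another
facet, then it inherits the label of that other facet. At the end all
subdivisions are lifted back to $\R^d$.

Let $d=k+m$. We write the coordinates as
\[
(y_1,\dots,y_k,z_m,z_{m-1},\dots,z_1),
\]
so that $z_t$ is vertical in round $t$. The letter $s$ always denotes a
sign $\pm1$, with $-1$ referring to floors and $+1$ to ceilings. A cell
of round $m+1$ descends from one prism in each of the first $m$ rounds.
The labels of the floors and ceilings of these prisms form its
\emph{signature}. Every cell of round $m+1$ yields at least one cell of
the final decomposition, so it suffices to exhibit many signatures.

Fix a point $y\in\R^k$ and polynomials $g_t^s$ on $\R^d$, for
$1\le t\le m$ and $s=\pm1$. Put $B_t=\{y\}\times[-2,2]^{m-t+1}$. We
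eliminate $z_1,\dots,z_m$ in turn. At the start of step $t$, each $g_r^s$
with $r\ge t$ has been turned into a smooth function on a neighborhood of
$B_t$ in $\R^{d-t+1}$. We call these the \emph{functions of step $t$}. The
step \emph{succeeds} if:
\begin{itemize}
\item[(E1)] the $z_t$-derivative of each of these functions is nowhere
zero on $B_t$;
\item[(E2)] the function obtained from $g_t^s$ is positive on
$B_t\cap\{z_t=0\}$ and negative on $B_t\cap\{z_t=2s\}$, for both $s$.
\end{itemize}
In that case the zero set of the function obtained from $g_t^s$ is a
graph $z_t=f_t^s$, where $f_t^s$ is smooth near $B_{t+1}$ and
\[
-2<f_t^-<0<f_t^+<2.
\]
We replace each function with $r>t$ by its minimum over
$f_t^-\le z_t\le f_t^+$. By (E1), this means substituting $z_t=f_t^-$ if
the function is increasing in $z_t$, and $z_t=f_t^+$ if it is decreasing.

If all $m$ steps succeed, we define the \emph{fiber}
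\[
Q=\{(y,z)\in B_1: f_t^-\le z_t\le f_t^+\text{ for all }t\}.
\]
It is compact and contains $(y,0)$. We call $y$ and the $g_t^s$ a
\emph{witness} for a list $(S_t^s)$ of $2m$ distinct surfaces of $\A$ if
all steps succeed, each $S_t^s$ coincides with $\{g_t^s=0\}$ in a
neighborhood of $Q$, and no other surface of $\A$ meets $Q$.

\begin{lemma}\label{l:witness}
A list $(S_t^s)$ that has a witness is the signature of a cell of round
$m+1$. This cell descends from the cell of $\A$ containing $(y,0)$, and
all $g_t^s$ are positive at that point.
\end{lemma}

\begin{proof}
Let $Q_t\subseteq B_t$ be the projection of $Q$ that forgets
$z_1,\dots,z_{t-1}$. We choose open neighborhoods $U_t$ of $Q_t$, for
$t=1,\dots,m+1$, small enough that (E1) holds on them. Let $\Omega_t$ be
the part of $U_t$ where all functions of step $t$ are positive. We
maintain two properties:
\begin{itemize}
\item[(i)] Each component of $\Omega_t$ lies in a cell of round $t$ that
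descends through prisms with floors labeled $S_q^-$ and ceilings labeled
$S_q^+$, for $q<t$.
\item[(ii)] Suppose that at $p\in U_t$ the function obtained from $g_r^s$
vanishes and all other functions of step $t$ are positive. Then near $p$
its zero set is a facet, labeled $S_r^s$, of the cell that (i) assigns to
its positive side.
\end{itemize}
For $t=1$ these hold by the definition of a witness, if $U_1$ is small.

Given $U_t$, let $I(p)$ be the vertical segment from $f_t^-(p)$ to
$f_t^+(p)$ over a point $p$. Choose $U_{t+1}$ so small that
$I(p)\subset U_t$ for all $p\in U_{t+1}$. The function obtained from
$g_t^s$ vanishes at one endpoint of $I(p)$ and is positive on the rest.
Every other function of step $t$ is strictly monotone on $I(p)$, and its
minimum there is the value at $p$ of the corresponding function of step
$t+1$.

Let $p\in\Omega_{t+1}$. Then the relative interior of $I(p)$ lies in
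$\Omega_t$. By (ii) and (E1), its endpoints are smooth points of facets
labeled $S_t^-$ and $S_t^+$, with nonvertical tangent hyperplanes. So
$I(p)$ lies in no wall, and it joins the floor and the ceiling of a
prism. This gives (i) for $t+1$.

Next let $p\in U_{t+1}$ be as in (ii). The relative interior of $I(p)$
still lies in $\Omega_t$. At one endpoint $e$, exactly two functions of
step $t$ vanish: the one obtained from $g_r^s$, and one of those obtained
from $g_t^\pm$. Their gradients are independent, because the restriction
of the first to the zero set of the second has nonzero gradient, by (E1)
for step $t+1$. Hence $\Omega_t$ is a wedge near $e$, and by (ii) its
sides are facets labeled $S_r^s$ and $S_t^\pm$. The wall erected from
their common ridge projects to the zero set through $p$, which receives
the label $S_r^s$. This gives (ii) for $t+1$.

No functions remain after step $m$, so $y\in\Omega_{m+1}$, and (i)
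provides the required cell. Since $f_t^-<0<f_t^+$, descending induction
on $t$ shows that the projection of $(y,0)$ lies in $\Omega_t$ for every
$t$. This proves the last assertion.
\end{proof}

\begin{lemma}\label{l:stable}
A list that has a witness still has one after a sufficiently small
perturbation of the surfaces, meaning the coefficients of their equations
or, for simplices, their vertices. The fiber varies continuously.
\end{lemma}

\begin{proof}
Conditions (E1) and (E2) are strict inequalities on compact sets. By the
implicit function theorem and induction on $t$, the functions of step $t$
and the $f_t^s$ vary continuously together with their first derivatives.
So all steps still succeed, and $Q$ varies continuously. A surface
disjoint from the compact set $Q$ stays disjoint from it. If $S_t^s$ is a
simplex, then its hyperplane meets $Q$ only in the relative interior of
$S_t^s$, and this persists as well.
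\end{proof}

\section{The construction for Theorem~\ref{t:quadrics}}

We take $k=2$ and $m=d-2$, and we call the first two coordinates $y^-$ and
$y^+$. In each round the floors will split the current range of $y^-$
into at least $N$ parts, and the ceilings will do the same for $y^+$.

Let $\psi(\xi)=\xi^2$ for quadrics, and $\psi(\xi)=|\xi|/2$ for
simplices. In both cases $\psi$ is even, increases with $|\xi|$, and maps
$(0,\frac12)$ onto $(0,\frac14)$. Let $N$ be a positive integer and put
$\lambda=4(N+1)$. Define affine functions
\[
v_0^s=y^s,\qquad v_t^s=M_t\,(1-sz_t+v_{t-1}^s)\quad(1\le t\le m),
\]
where the rapidly increasing numbers $M_t$ are given by
\[
V_0=1,\qquad M_t=2\lambda(\lambda V_{t-1}+N)+1,\qquad
V_t=M_t(3+V_{t-1}).
\]
Thus $|v_t^s|\le V_t$ on the box $B=[-1,1]^2\times[-2,2]^m$. Our surfaces
are the zero sets of
\[
h_{t,j}^s=v_t^s+\psi(\lambda v_{t-1}^s+j),
\qquad 1\le t\le m,\quad 1\le j\le N,\quad s=\pm1.
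\]
In the first case these are $2mN$ quadrics. In the second case each zero
set consists of two half-hyperplanes. We replace each half-hyperplane by
a $(d-1)$-simplex that agrees with it in a neighborhood of $B$, and we
obtain $4mN$ simplices.

Write
\begin{equation}\label{e:mono}
h_{t,j}^s=M_t(1-sz_t)+\bigl[M_tv_{t-1}^s+\psi(\lambda v_{t-1}^s+j)\bigr].
\end{equation}
The first term in the bracket dominates: for $|v|\le V_{t-1}$, the slope
of $v\mapsto\psi(\lambda v+j)$ is at most $M_t-1$ in absolute value. So on
$B$ the bracket increases with $v_{t-1}^s$, with slope at least $1$.
Moreover, $v_{t-1}^s$ has a negative coefficient at each $sz_q$ with
$q<t$. Hence $h_{t,j}^s$ is strictly decreasing on $B$ in each of
$sz_1,\dots,sz_t$.

\begin{lemma}\label{l:quadrics}
For every choice of indices $j_t^s\in\{1,\dots,N\}$ there is a witness
for a list $(S_t^s)$ in which $S_t^s$ is a surface coming from
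$h^s_{t,j_t^s}$.
\end{lemma}

\begin{proof}
We define numbers $a_t^s\in(-\frac14,0)$ backwards, starting from
$a_m^s=-\frac18$. Given $a_t^s$, let $\xi_t^s\in(0,\frac12)$ satisfy
$\psi(\xi_t^s)=-a_t^s$, and put
\[
a_{t-1}^s=-(j_t^s+\xi_t^s)/\lambda\in(-\tfrac14,0).
\]
Let $y=(a_0^-,a_0^+)$. For quadrics let $g_t^s=h^s_{t,j_t^s}$. For
simplices let $g_t^s=v_t^s-\frac12(\lambda v_{t-1}^s+j_t^s)$, which is one
of the two affine pieces of $h^s_{t,j_t^s}$. By the discussion of
\eqref{e:mono}, in both cases $g_t^s$ has a negative derivative on $B$
with respect to each of $sz_1,\dots,sz_t$.

We claim that every step succeeds, and that over $y$ each $f_t^s$ is the
constant determined by
\begin{equation}\label{e:f}
M_t(1-sf_t^s+a_{t-1}^s)=a_t^s.
\end{equation}
Suppose this is known before step $t$. By monotonicity, the substitutions
made so far in $g_r^s$, $r\ge t$, were $z_q=f_q^s$ for $q<t$. Over $y$
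these are constants in $[-2,2]$, so (E1) holds. They give
$v_{t-1}^s=a_{t-1}^s$, and therefore they turn $g_t^s$ into
\[
M_t(1-sz_t+a_{t-1}^s)-a_t^s.
\]
This is positive at $z_t=0$ and negative at $z_t=2s$, which proves (E2)
and \eqref{e:f}.

The fiber $Q$ is thus a product of intervals. On $Q$, the function
$h_{t,j}^s$ attains its minimum exactly on the face where $z_q=f_q^s$ for
all $q\le t$, and so does $g_t^s$. The minimum of $h_{t,j}^s$ equals
\[
\psi(j-j_t^s-\xi_t^s)-\psi(\xi_t^s).
\]
This is zero for $j=j_t^s$. It is positive for all other $j$, since then
$|j-j_t^s-\xi_t^s|>\frac12$. So the surfaces with other indices miss $Q$.

Finally, on that face we have $\lambda v_{t-1}^s+j_t^s=-\xi_t^s<0$. In
the case of simplices, therefore, one of the two simplices coming from
$h^s_{t,j_t^s}$ coincides with $\{g_t^s=0\}$ near $Q$, and the other one
misses $Q$.
\end{proof}

By Lemmas~\ref{l:witness} and~\ref{l:quadrics}, the decomposition has at
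least $N^{2m}=N^{2d-4}$ cells. On the square $[-\frac14,0]^2\times\{0\}$
we have $v_t^s>0$ for all $t\ge1$, so no surface meets this square. Hence
all the cells we found lie in one cell of the arrangement.

Given $n$, take $N=\lfloor n/(4m)\rfloor$ and add surfaces that miss $B$
until there are $n$ in total. This proves Theorem~\ref{t:quadrics}.

\section{The construction for Theorem~\ref{t:hyperplanes}}
\label{s:hyperplanes}

The previous construction relies on floors that go up and down many
times, which is impossible in a convex cell. Instead, we record the index
$j$ of a floor or ceiling of round $t$ in a slight tilt in the direction
$z_{t+1}$. The difference between its heights near $z_{t+1}=1$ and near
$z_{t+1}=-1$ is then proportional to $j$. A facet of round $t+2$ copies
one of these two heights into the coordinate $z_{t+2}$. The hyperplanes
of round $t+3$ compare this copy with the other height, and so recover
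$j$. They use it to extract the next digit of one of the coordinates of
$y$. Since this takes three rounds and there are two signs, we use six
such coordinates.

Let $k=6$ and $m=d-6$, and call the first six coordinates $y_t^s$, for
$t=1,2,3$ and $s=\pm1$. Given $N$, put
\[
K=4N+1,\qquad M=256\,mK^mN^2,
\]
and let $L$ be sufficiently large in terms of $M$. Until the end of the
proof of Lemma~\ref{l:hyp}, the symbols $O(\cdot)$ and $o(\cdot)$ refer to
$L\to\infty$ with all other parameters fixed.

Define affine functions on $\R^d$ by
\begin{align*}
u_t^s&=L^2(1-sz_t) &&(1\le t\le m),\\
\rho_t^s&=4\bigl(u_t^s+u_{t+2}^{-s}/M\bigr) &&(1\le t\le m-3),\\
\sigma_t^s&=y_t^s &&(1\le t\le3),\\
\sigma_{t+3}^s&=K(\sigma_t^s-\rho_t^s) &&(1\le t\le m-3).
\end{align*}
We set $u_t^s=0$ for $t\le0$, and $z_{m+1}=0$. The \emph{pattern} of a
pair $(t,s)$ is the sequence of signs $\pi_1,\dots,\pi_t$ in which
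$\pi_q=s$ if $q\equiv t\pmod3$, and $\pi_q=-s$ otherwise. Our $2mN$
hyperplanes are the zero sets of
\begin{equation}\label{e:h}
h_{t,j}^s=u_t^s+Mu_{t-2}^{-s}+j^2-2j\sigma_t^s+\frac{js}{8}z_{t+1}
+\frac1L\sum_{q<t}u_q^{\pi_q},
\end{equation}
where $1\le t\le m$, $1\le j\le N$, $s=\pm1$, and $\pi$ is the pattern of
$(t,s)$.

Apart from a multiple of a coordinate of $y$, the function $-\sigma_t^s$
is a positive combination of the $\rho_q^s$ with $q<t$ and
$q\equiv t\pmod3$. For such $q$ we have $\pi_q=s$ and $\pi_{q+2}=-s$.
Therefore
\begin{equation}\label{e:expand}
h_{t,j}^s=u_t^s+\sum_{q<t}\Bigl(c_q+\frac1L\Bigr)u_q^{\pi_q}
+\frac{js}{8}z_{t+1}+\ell(y),
\end{equation}
where the numbers $c_q\ge0$ and the affine function $\ell$ depend on
$t,j,s$, but not on~$L$.

Now choose arbitrary indices $j_t^s\in\{1,\dots,N\}$, and put
\[
\bar\sigma_t^s=\sum_{i\ge0,\ t+3i\le m}j_{t+3i}^s\,K^{-i}.
\]
Whenever the indices are in range, we have
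\begin{equation}\label{e:digits}
0\le\bar\sigma_t^s-j_t^s\le\frac{N}{K-1}=\frac14,
\qquad
\bar\sigma_{t+3}^s=K(\bar\sigma_t^s-j_t^s).
\end{equation}
Let $y$ be the point with $y_t^s=\bar\sigma_t^s$ for $t=1,2,3$, and let
$g_t^s=h^s_{t,j_t^s}$. We run the elimination of
Section~\ref{s:witness}. We also carry every $h_{r,j}^s$ through steps
$1,\dots,r$, each time replacing it by its minimum over
$f_t^-\le z_t\le f_t^+$. All statements below are made over the fixed
point~$y$.

\begin{lemma}\label{l:hyp}
If $L$ is sufficiently large, then every step $t$ succeeds, and the
following hold for both signs $s$.
\begin{itemize}
\item[(a)] Let $r\ge t$, and let $\pi$ be the pattern of $(r,s)$. At the
start of step $t$, the function obtained from any $h_{r,j}^s$ is affine,
and its coefficient at $z_t$ has sign $-\pi_t$.
\item[(b)] The equation $z_t=f_t^s$ has the form
$u_t^s=\alpha_t^s+\beta_t^sz_{t+1}$, where $\alpha_t^s=O(1)$ and
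$\beta_t^s=-sj_t^s/8+o(1)$.
\item[(c)] If $t\ge3$, then
$\bigl|\alpha_t^s+M(\alpha_{t-2}^{-s}-j_{t-2}^{-s}/8)\bigr|\le3N^2$.
\item[(d)] For $i\ne j_t^s$, the function obtained from $h_{t,i}^s$ after
step $t$ is positive on $B_{t+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $t$. Let $r\ge t$, and let $\pi$ be the pattern of
$(r,s)$. By (a) for the earlier steps, the substitutions made in
$h_{r,j}^s$ were $z_q=f_q^{\pi_q}$ for $q<t$. By (b), they turn
$z_1,\dots,z_{t-1}$ into affine functions of $z_t$, and uniformly for
$|z_t|\le2$ we have
\begin{equation}\label{e:small}
u_q^{\pi_q}=O(1),\qquad z_q=\pi_q+O(L^{-2})\qquad(q<t).
\end{equation}
Applying (b) once more gives
\begin{equation}\label{e:height}
u_q^{\pi_q}=\alpha_q^{\pi_q}-\pi_q\pi_{q+1}\,j_q^{\pi_q}/8+o(1)
\qquad(q\le t-2).
\end{equation}

Consider the expansion \eqref{e:expand} of $h_{r,j}^s$. By
\eqref{e:small}, the terms with $q<t$ contribute $O(1)$ to the
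coefficient at $z_t$. The term containing $u_t^{\pi_t}$ contributes
$-\pi_t$ times a number that is at least $L$. No other term involves
$z_t$. This proves (a) and (E1).

From now on let $\pi$ be the pattern of $(t,s)$. We estimate $\sigma_t^s$
after the substitutions. Let $q<t$ with $q\equiv t\pmod3$. Then $\pi_q=s$
and $\pi_{q+1}=\pi_{q+2}=-s$. By \eqref{e:height},
\[
u_q^s=\alpha_q^s+j_q^s/8+o(1).
\]
By (b) and (c) for the pair $(q+2,-s)$, and since $|z_{q+3}|\le2$,
\[
\bigl|u_{q+2}^{-s}+M(\alpha_q^s-j_q^s/8)\bigr|\le3N^2+N/4+o(1).
\]
The number $\alpha_q^s$ cancels in $\rho_q^s$, and for large $L$ we obtain
\[
|\rho_q^s-j_q^s|\le16N^2/M.
\]
Comparing the recurrence for $\sigma$ with \eqref{e:digits} now gives
$|\sigma_t^s-\bar\sigma_t^s|\le mK^m\cdot16N^2/M=1/16$. (For $t\le3$ the
two quantities are equal.) Hence
\begin{equation}\label{e:sigma}
|\sigma_t^s-j_t^s|\le\frac5{16}\qquad\text{for all }|z_t|\le2.
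\end{equation}

Write $j=j_t^s$. By \eqref{e:h} and \eqref{e:small}, the function obtained
from $g_t^s$ is
\[
u_t^s+G(z_t)+\frac{js}8z_{t+1},
\qquad\text{where}\quad
G=Mu_{t-2}^{-s}+j^2-2j\sigma_t^s+o(1).
\]
Here $G$ is affine and is $O(1)$ on $[-2,2]$. The term $u_t^s$ equals
$L^2$ at $z_t=0$ and $-L^2$ at $z_t=2s$, so (E2) holds. On the zero set
we have $u_t^s=O(1)$, and hence $z_t=s+O(L^{-2})$. It follows that there
\[
u_t^s=-G(s)-\frac{js}8z_{t+1}+o(1),
\]
uniformly for $|z_{t+1}|\le2$. This proves (b), with
$\alpha_t^s=-G(s)+o(1)$. (For $t=m$ the coefficient $\beta_t^s$ plays no
role, and we set it to $-sj/8$.)

If $t\ge3$, then $\pi_{t-2}=\pi_{t-1}=-s$, so \eqref{e:height} gives
$u_{t-2}^{-s}=\alpha_{t-2}^{-s}-j_{t-2}^{-s}/8+o(1)$. By \eqref{e:sigma}
we have $|j^2-2j\sigma_t^s|\le2N^2$. Substituting into $G(s)$ proves (c).

Finally, the functions $h_{t,i}^s$ for different $i$ undergo the same
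substitutions, and by \eqref{e:h},
\[
h_{t,i}^s-h_{t,j}^s=(i-\xi)^2-(j-\xi)^2,
\qquad\text{where}\quad \xi=\sigma_t^s-\frac{s}{16}z_{t+1}.
\]
By \eqref{e:sigma} we have $|\xi-j|\le7/16$ for $|z_{t+1}|\le2$. So the
difference is positive for every integer $i\ne j$. Since $h_{t,j}^s$
becomes zero in step $t$, this proves (d).
\end{proof}

There are finitely many choices of the indices, so one value of $L$ works
for all of them. Each step replaces a function by its minimum over a
segment. Hence (d) shows that every $h_{t,i}^s$ with $i\ne j_t^s$ is
positive on the fiber $Q$, and we have a witness.

By Lemma~\ref{l:witness} the decomposition has at least
$N^{2m}=N^{2d-12}$ cells. They all lie in the convex cell on which every
$h_{t,j}^s$ is positive. To make this cell bounded, add the $2d$ facet
hyperplanes of a cube that contains all the fibers in its interior.
Taking $N=\lfloor(n-2d)/(2m)\rfloor$ proves
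Theorem~\ref{t:hyperplanes}.

\section{Many cells in every coordinate system}

We now derive Theorem~\ref{t:frames} by stretching the coordinate axes by
very different factors. In this section the coordinates are
$x_1,\dots,x_d$, and $x_d$ is vertical in the first round.

An invertible lower triangular linear map sends vertical lines to
vertical lines, and it induces a map of the same kind on $\R^{d-1}$. So it
carries the vertical decomposition of an arrangement to that of its
image. The same is true of translations.

We also need Gaussian elimination with pivoting, in the following form.

\begin{lemma}\label{l:pivot}
For every invertible $d\times d$ matrix $A$ there is a permutation matrix
$P$ such that $AP=TU$, where $T$ is lower triangular, and $U$ is upper
triangular with unit diagonal and all entries in $[-1,1]$.
\end{lemma}

\begin{proof}
For $i=1,\dots,d$, swap two columns to bring an entry of largest absolute
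value in row $i$ to the diagonal. Divide row $i$ by this entry, and
subtract multiples of the row from the later rows to clear column $i$
below the diagonal. The result is $U$, and all the row operations are
lower triangular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:frames}]
Let $\A$ be one of the arrangements constructed above, with at most
$n/d!$ surfaces, and let $W$ be the number of lists for which we found
witnesses. Let $C$ be a closed cube containing all their fibers in its
interior. By Lemma~\ref{l:stable} there is an $R>1$ with the following
property. If a matrix $E$ differs from the identity by at most $1/R$ in
each entry, then $E\A$ has witnesses for $W$ lists, with fibers in the
interior of $EC$.

Put $D=\operatorname{diag}(R^d,R^{d-1},\dots,R)$. Let $\A^*$ be the union
of the $d!$ arrangements $PD\A+b_P$, where $P$ ranges over the
permutation matrices. We choose the vectors $b_P$ so that each box
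$PDC+b_P$ is missed by the surfaces of all other copies. For simplices it
suffices to put the copies far apart. For quadrics and hyperplanes, first
choose the $b_P$ generically, so that for $P'\ne P$ the highest-degree
part of each equation of $PD\A$ is nonzero at $b_{P'}-b_P$. Then multiply
all the $b_P$ by a sufficiently large number.

Consider any affine coordinate system, and let $A$ be its linear part. We
have to count the cells in the vertical decomposition of $A\A^*$. Write
$AP=TU$ as in Lemma~\ref{l:pivot}. Then
\[
APD=(TD)E,\qquad\text{where}\quad E=D^{-1}UD.
\]
The matrix $E$ is upper triangular with unit diagonal, and for $i<j$ we
have $|E_{ij}|=R^{i-j}|U_{ij}|\le1/R$.

Apply the lower triangular map $(TD)^{-1}$ and a suitable translation to
$A\A^*$. This does not change the number of cells in the decomposition.
The resulting arrangement contains $E\A$, and all its other surfaces miss
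$EC$. So it has witnesses for $W$ lists, and by Lemma~\ref{l:witness} its
decomposition has at least $W$ cells.

We have $W=\Omega(n^{2d-4})$ for quadrics and simplices, and
$W=\Omega(n^{2d-12})$ for hyperplanes. To get exactly $n$ surfaces, add
some that miss all the boxes.
\end{proof}

\section{Discussion}

For general surfaces, Theorems~\ref{t:upper} and~\ref{t:quadrics}
determine the exponent in every dimension $d\ge4$. What remains there is
the factor $n^\eps$.

\subsection{The exponent for hyperplanes}

For hyperplanes the exponent lies between $\max(d,2d-12)$ and $2d-4$. In
particular, we do not know whether it exceeds $d$ for $5\le d\le12$. The
loss in our construction comes from the three rounds needed to recover an
index, which force us to spend six coordinates instead of two. We have no
reason to think that $12$ is the best constant.

A hyperplane is a limit of spheres of large radius. So by
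Lemma~\ref{l:stable} the bound $\Omega(n^{2d-12})$ also holds for
congruent spheres, and the same question arises for them.

\subsection{Other decompositions}

Our bounds concern the vertical decomposition only. Arrangements of
hyperplanes, for example, can be triangulated with $O(n^d)$ simplices
\cite{AS}. Theorem~\ref{t:frames} shows that for $d\ge13$ the vertical
decomposition can be polynomially larger than such a triangulation in
every global coordinate system. It does not cover variants that choose a
new vertical direction separately for each cell of each round, and it
would be interesting to know how many cells these need.

\end{document}
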